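\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}


\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Regularity of optimal transportation on the Wiener space]
{Hessian metrics, dimension-free Sobolev estimates, and regularity of optimal transportation on the Wiener space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that optimal transportation on the Wiener space is smooth in the sense of the Malliavin calculus. Let $T=I+\nabla\varphi$ be the optimal mapping of $e^{-v}\gamma$ onto $e^{-w}\gamma$, where $v$ and $w$ are bounded or, more generally, have bounded oscillation on Cameron--Martin balls of unit radius. If $v$ and $w$ have $k\ge2$ derivatives in all $L^p(\gamma)$, then $\varphi$ has $k+2$ derivatives in all $L^p(\gamma)$ and solves the Monge--Amp\`ere equation. No convexity or smallness is assumed, and the gain of two derivatives is optimal. The same holds if $v=0$ and $w$ is a Lipschitz perturbation of a convex function. The proof consists of dimension-free a priori estimates for the diffusion generated by the Hessian metric. We also settle Kolesnikov's question on the geodesic convexity of this metric.
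\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the following problem. Let $\gamma$ be the standard Gaussian measure on $X=\R^\infty$ (our model of the Wiener space) or on $X=\R^d$. Let $H=\ell^2$ or $H=\R^d$ be its Cameron--Martin space. Consider two probability measures
$$
\mu=e^{-v}\gamma,\qquad \nu=e^{-w}\gamma .
$$
Feyel and \"Ust\"unel \cite{FU04} proved that if the infimum $W_2^2(\mu,\nu)$ of $\int|x-y|_H^2\,d\pi$ over the couplings $\pi$ of $\mu$ and $\nu$ is finite, then it is attained at a unique coupling, which is concentrated on the graph of a mapping $T$. Formally $T=I+\nabla\varphi$, and $\varphi$ solves the Monge--Amp\`ere equation
\begin{equation}\label{MA}
e^{-v}=e^{-w(T)}\,{\det}_2(I+D^2\varphi)\,\exp\Bigl(\mathcal L\varphi-\frac12|\nabla\varphi|^2\Bigr).
\end{equation}
Here $\mathcal L$ is the Ornstein--Uhlenbeck operator and $\det_2$ is the Carleman--Fredholm determinant. Is $\varphi$ smooth if $v$ and $w$ are?

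On $\R^d$ this is answered by the theory of Caffarelli \cite{Caf90}, \cite{Caf92}. For densities bounded away from zero and infinity the potential is locally two derivatives smoother than the data. All the constants of this theory depend on $d$. On the Wiener space smoothness is measured in the Sobolev classes $W^{k,p}(\gamma)$, where derivatives are taken along $H$ and equipped with the Hilbert--Schmidt norm. We write
$$
\DD^k=\bigcap_{p<\infty}W^{k,p}(\gamma),\qquad \DD^\infty=\bigcap_k\DD^k .
$$
There is no Sobolev embedding here, and an element of $\DD^\infty$ need not be continuous. So one cannot localize the equation or freeze its coefficients in the usual way. Kolesnikov \cite{Kol14} points to the regularity of $\varphi$ as an open problem, and this is one of his reasons for studying the Hessian metric and the computations of Calabi \cite{Cal}.

Let us recall what is known. For $\mu=\gamma$ and convex $w$ the contraction theorem \cite{Caf00} leads to $\varphi\in W^{2,2}(\gamma)$ and to (\ref{MA}), see \cite{FU06}. Bogachev and Kolesnikov \cite{BK} obtained square integrable second derivatives and (\ref{MA}) when $\nu=\gamma$ and $\mu$ has finite Fisher information. They also gave sufficient conditions for the existence of third derivatives. Related estimates were found by Fang and Nolot \cite{FN}. For uniformly log-concave targets, $L^p$-estimates of the operator norm of $DT$ are proved in \cite{Kol13}. Very recently Gw\'o\'zd\'z \cite{Gw2} established a dimension-free Lipschitz bound for $\mu=\gamma$ and Lipschitz $w$, as conjectured in \cite{FMS}. She also solved the problem from \cite{Kol14} on targets of bounded diameter \cite{Gw1}. As far as we know, infinite differentiability of $\varphi$ has remained open even for $v=0$ and convex $w$.

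We assume that one of the following two conditions holds with some constant $B$. The inequalities are required for every $h\in H$ and almost every $x$.
\begin{enumerate}
\item[(I)] $|v(x+h)-v(x)|\le B(1+|h|)$ and $|w(x+h)-w(x)|\le B(1+|h|)$.
\item[(II)] $v=0$ and $w=w_0+w_1$, where $2w_0(x)\le w_0(x+h)+w_0(x-h)$ and $|w_1(x+h)-w_1(x)|\le B|h|$.
\end{enumerate}
Condition (I) is the counterpart of Caffarelli's assumption. It holds for densities bounded away from zero and infinity, for log-Lipschitz densities, and for their products. Throughout, $|\cdot|$ is the Hilbert--Schmidt norm of a tensor and $\|\cdot\|$ is the operator norm.

\begin{theorem}\label{main}
Let $k\ge2$ and let $v,w\in\DD^k$ satisfy {\rm(I)} or {\rm(II)}. Then $T=I+\nabla\varphi$ with
$$
\varphi\in\DD^{k+2},\qquad \int\varphi\,d\gamma=0 .
$$
Almost everywhere $I+D^2\varphi$ is invertible and (\ref{MA}) holds. For every $p<\infty$ there exist $q$ and $C$, depending only on $p,k,B$, such that
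\begin{multline}\label{main-est}
\|\varphi\|_{W^{k+2,p}(\gamma)}+\bigl\|\,\|(I+D^2\varphi)^{-1}\|\,\bigr\|_{L^p(\gamma)}
\\ \le C\Bigl(1+\sum_{j=1}^k\bigl(\|D^jv\|_{L^q(\mu)}+\|D^jw\|_{L^q(\nu)}\bigr)\Bigr)^C .
\end{multline}
\end{theorem}

In particular, for $X=\R^d$ the estimate does not depend on $d$. Since (I) is symmetric in $\mu$ and $\nu$, we get

\begin{corollary}
If $v,w\in\DD^\infty$ are bounded, then both $T$ and $T^{-1}$ differ from the identity by gradients of functions from $\DD^\infty$.
\end{corollary}

\begin{example}
Let $\gamma$ be the classical Wiener measure and $w(x)=\int_0^1U(x_t)\,dt+c$, where $U$ is any polynomial bounded from below, for instance a double well. Such a $U$ is a sum of a convex and a Lipschitz function, so {\rm(II)} holds. Thus the optimal transportation of $\gamma$ onto the Gibbs measure $e^{-w}\gamma$ has a potential in $\DD^\infty$.
\end{example}

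The number $k+2$ cannot be increased, and the theorem fails if (I) and (II) are simply dropped (Remark \ref{sharp}). We do not treat the case $k=1$.

Let us describe the proof. We work in $\R^d$ with the diffusion operator $L$ of the metric $g=I+D^2\varphi$. The first difficulty is that $w$ is not convex and $D^2w$ is known only in $L^p$. This produces a term in $L\log\|g\|$ which is of the leading order and has a large unbounded coefficient of the wrong sign. We prove a dimension-free H\"older estimate for $T$ with a small exponent (Section 3). From it we build a bounded auxiliary function, one for each level of $\|g\|$, which dominates the bad term (Section 4). After this the Bakry--\'Emery tensor is bounded from below in every $L^p$, which gives the Hilbert--Schmidt norm of $D^2\varphi$ (Section 5). The third derivatives come from an integral form of Calabi's inequality (Section 6). This much regularity of the coefficients suffices for an analog of Meyer's inequality \cite{Mey} for $L$, which yields all the remaining derivatives (Section 7). In Section 8 we pass to the limit $d\to\infty$.

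The short Section 9 is independent of the theorem. There we use Calabi's tensor to show that the assumption of geodesic convexity in the diameter bound of \cite{Kol14} is always satisfied.

\section{The diffusion operator}

In Sections 2--7 we assume that $X=\R^d$ and that (I) or (II) holds. In case (I) we set $w_0=0$, $w_1=w$. We also assume that the data are \emph{regular}: the functions $v,w_0,w_1$ are smooth and all their derivatives of positive order are bounded. These bounds never enter the final estimates. Note that a regular pair satisfies (I) with some large constant, and so does the reversed pair $(\nu,\mu)$.

Set
$$
V=\tfrac12|x|^2+v,\quad W=\tfrac12|x|^2+w,\quad \Phi=\tfrac12|x|^2+\varphi,\quad g=D^2\Phi .
$$
The function $\Phi$ is smooth and convex, $T=\nabla\Phi$ is a diffeomorphism of $\R^d$ (see \cite{Caf92}, \cite{CEF}), and
\begin{equation}\label{ma}
\log\det g=W(T)-V .
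\end{equation}
The Legendre transform $\Psi$ of $\Phi$ is the potential of the reversed pair. Put
$$
Lf=\Tr(g^{-1}D^2f)-\langle\nabla W(T),\nabla f\rangle,\qquad
\Gamma(f,h)=\langle g^{-1}\nabla f,\nabla h\rangle,\qquad N=1-L,
$$
and $\Gamma(f)=\Gamma(f,f)$. On tensor-valued functions $L$ acts componentwise in the standard coordinates, and $\Gamma$ is summed over the components.

We recall the identities we need from \cite[Sections 2, 4, 7]{Kol14}. One has $\int\Gamma(f,h)\,d\mu=-\int fLh\,d\mu$ for test functions. The change of variables $y=T(x)$ turns $L$ and $\Gamma$ into the corresponding objects of the reversed pair. Further,
\begin{equation}\label{first}
LT=-\nabla V,\qquad Lx=-\nabla W(T).
\end{equation}
Calabi's tensor $A_{ij}=\Tr(g^{-1}\partial_ig\,g^{-1}\partial_jg)$ is non-negative, and
\begin{equation}\label{second}
\begin{aligned}
Lg&=-D^2V+g\,D^2W(T)\,g+A,\\
Lg^{-1}&=-D^2W(T)+g^{-1}D^2V\,g^{-1}+g^{-1}Ag^{-1}.
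\end{aligned}
\end{equation}
The Bakry--\'Emery tensor of $M=(\R^d,g,\mu)$ is
\begin{equation}\label{BE}
{\rm R}_{\infty,\mu}=\tfrac14A+\tfrac12D^2V+\tfrac12\,g\,D^2W(T)\,g .
\end{equation}
Finally, let $S=\Tr(g^{-1}A)=\Phi^{ijk}\Phi_{ijk}$, where indices are raised by $g^{-1}$. The Calabi-type inequality of \cite[Section 7]{Kol14} reads
\begin{multline}\label{calabi}
LS\ge3\Tr\bigl(g^{-1}D^2V\,g^{-1}A\bigr)+3\Tr\bigl(D^2W(T)A\bigr)
\\+2\Gamma(D^2v,g^{-1})+2\Gamma(D^2w(T),g).
\end{multline}
The last two terms are $-2V_{ijk}\Phi^{ijk}$ and $2W_{ijk}(T)\Phi_{ijk}$, written in a form suitable for integration by parts.

To keep track of the constants, write $\|\cdot\|_p$ for the norm of $L^p(\mu)$ and set
$$
\cD=1+\sum_{j=1}^k\bigl(|D^jv|+|D^jw|\circ T\bigr).
$$
Thus $\|D^2V\|\le\cD$, $\|D^2W(T)\|\le\cD$ and $|\nabla w_1(T)|\le(1+B)\cD$. A function or a number $F$ is called \emph{controlled} if for every $p<\infty$ there exist $q$ and $C$, independent of the dimension and depending on the data only through $B$, such that $\|F\|_p\le C\|\cD\|_q^C$. Sums, products and positive powers of controlled functions are controlled. The letter $\cP$ denotes a controlled function, not less than $1$, which may change from line to line.

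\section{A dimension-free H\"older estimate}

Set
$$
u_h(x)=\Phi(x+h)-\Phi(x)-\langle T(x),h\rangle\ge0 .
$$
The first step below is Caffarelli's argument with second differences \cite{Caf00}. In the second step we maximize over three collinear points, as in Korevaar's concavity principle \cite{Kor}. Maximum principles in which the point and the increment vary together are also used in \cite{Gw1}.

\begin{lemma}\label{holder}
There exist $K\ge1$ and $\alpha\in(0,1)$, depending only on $B$, such that for all $x$ and $|h|\le1$
$$
|T(x+h)-T(x)|\le K,\qquad u_h(x)\le K|h|^{1+\alpha}.
$$
\end{lemma}

\begin{proof}
We start with qualitative bounds. Let $y=T(x)\ne0$ and let $E$ be the unit ball centered at $x+2y/|y|$. For $z\in E$ monotonicity gives $\langle T(z),z-x\rangle\ge\langle y,z-x\rangle\ge|y|$, so $|T(z)|\ge|y|/3$. Hence $\nu(|\cdot|\ge|y|/3)\ge\mu(E)$. Since $v$ and $w$ are Lipschitz, this shows that $T$ grows at most linearly. The same is true for $T^{-1}$, so $\Psi$ grows at most quadratically. Thus, with constants depending on the data,
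\begin{equation}\label{growth}
|T(x)|\le C(1+|x|),\qquad \Phi(x)\ge c|x|^2-C .
\end{equation}
We also have $W((1+\eps)y)\ge W(y)-\eps\,{\rm Lip}(w)^2$ for $\eps>0$. In this proof we normalize $\Phi$ by $\min\Phi=0$.

{\bf Step 1}. Fix $|h|\le2$. By (\ref{growth}) the function
$$
\tfrac12\bigl(\Phi(x+h)+\Phi(x-h)\bigr)-(1+\eps)\Phi(x)
$$
attains its maximum at some $x$. At this point $T(x\pm h)=(1+\eps)T(x)\pm z$ for some vector $z$, and $\frac12(g(x+h)+g(x-h))\le(1+\eps)g(x)$. Apply the concavity of $\log\det$, equation (\ref{ma}) and the convexity of $w_0$. We get, as $\eps\to0$,
$$
\tfrac12|z|^2-B(1+|z|)\le\tfrac12|h|^2+B(1+|h|)+o(1).
$$
So $|z|\le C(B)$, and the maximum is at most $\langle z,h\rangle\le2C(B)$. Letting $\eps\to0$ we obtain $u_h+u_{-h}\le K$ everywhere, with $K=K(B)\ge1$. The convex function $h\mapsto u_h(x)$ therefore takes values in $[0,K]$ for $|h|\le2$. Its gradient $T(x+h)-T(x)$ is bounded by $K$ for $|h|\le1$.

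{\bf Step 2}. For $\lambda\in[0,1]$ and $r=|b-a|\le1$ put $x=(1-\lambda)a+\lambda b$ and
$$
F_\eps(a,b,\lambda)=(1-\lambda)\Phi(a)+\lambda\Phi(b)-(1+\eps)\Phi(x)-K\lambda(1-\lambda)r^{1+\alpha}.
$$
We claim that $F_0\le0$ for a suitable $\alpha$. Dividing by $\lambda$ and letting $\lambda\to0$, we then obtain the lemma.

By convexity
$$
(1-\lambda)\Phi(a)+\lambda\Phi(b)-\Phi(x)\le\lambda(1-\lambda)\langle T(b)-T(a),b-a\rangle\le K\lambda(1-\lambda)r .
$$
So if the claim fails, then for every small $\eps>0$ the function $F_\eps$ attains a positive maximum, at a point with $0<\lambda<1$ and $0<r<1$. Put $e=(b-a)/r$. Differentiation in $a$ and $b$ gives
$$
(1-\lambda)T(a)+\lambda T(b)=(1+\eps)T(x),\qquad T(b)-T(a)=(1+\alpha)Kr^\alpha e .
$$
Now consider the variation $(a+t\eta,\,b+t\eta,\,\lambda+t\sigma/r)$, where $\eta\in\R^d$ and $\sigma\in\R$. It preserves $r$ and moves $x$ to $x+t(\eta+\sigma e)$. With $\bar g=(1-\lambda)g(a)+\lambda g(b)$, the second derivative in $t$ gives
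$$
\langle\bar g\eta,\eta\rangle+2Kr^{\alpha-1}\sigma\bigl((1+\alpha)\langle e,\eta\rangle+\sigma\bigr)
\le(1+\eps)\langle g(x)(\eta+\sigma e),\eta+\sigma e\rangle .
$$
Choose $\sigma=-(1+\alpha)\langle e,\eta\rangle$. Then
$$
\bar g\le(1+\eps)R\,g(x)R,\qquad R=I-(1+\alpha)e\otimes e,\qquad \det R=-\alpha .
$$
By the concavity of $\log\det$ and (\ref{ma}),
\begin{align*}
2\log\frac1\alpha\le{}& d\eps+\bigl[W(T(x))-(1-\lambda)W(T(a))-\lambda W(T(b))\bigr]
\\&+\bigl[(1-\lambda)V(a)+\lambda V(b)-V(x)\bigr].
\end{align*}
The first bracket is at most $B(1+K)+o(1)$, because $|T(b)-T(a)|\le K$ and $W-w_1$ is convex. The second one is at most $1+2B$. This is impossible if $\alpha=\alpha(B)$ is small enough.
\end{proof}

We call a smooth function \emph{tempered} if it and all its derivatives grow at most polynomially. The next lemma is purely qualitative.

\begin{lemma}\label{tempered}
The functions $\Phi$ and $g^{-1}$ are tempered.
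\end{lemma}

\begin{proof}
Here the constants may depend on $d$ and on the data. By Lemma \ref{holder} and convexity, $T$ is uniformly $\alpha$-H\"older on unit balls. By the same lemma for $\Psi$ and Legendre duality, $u_h\ge c|h|^{\beta}$ for $|h|\le1$, with some $\beta<\infty$.

Fix $x_0$ and put $\rho=2+|x_0|$. By (\ref{ma}) and (\ref{growth}), the $C^\alpha$-seminorm of $\log\det g$ on the unit ball around $x_0$ is at most $C\rho$. Take $t=c\rho^{-\beta/\alpha}$. The section $\{h:u_h(x_0)<t\}$ has diameter at most $2\rho^{-1/\alpha}$ and contains a ball of radius $t/K$. Put it in John's position, and multiply $h\mapsto u_h(x_0)-t$ by a constant so that its Hessian determinant equals $1$ at the minimum point. This constant is comparable to $1/t$, and the logarithm of the new determinant is bounded in $C^\alpha$.

Caffarelli's interior estimate \cite{Caf90} now bounds the normalized function in $C^{2,\alpha}$ on a ball of fixed size around its minimum. Returning to the original variables, we see that $g^{-1}$ and the $C^\alpha$-norm of $g$ are bounded by $C\rho^C$ on a ball of radius $c\rho^{-C}$ around $x_0$. Schauder estimates for the differentiated equation give the higher derivatives.
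\end{proof}

Since $\mu$ has Gaussian tails, this lemma justifies all the integrations by parts below and shows that all the integrals are finite.

\section{Bounds for the operator norms}

\begin{proposition}\label{opnorm}
The functions $\Lambda=\|g\|$ and $\Lambda'=\|g^{-1}\|$ are controlled. They are also bounded.
\end{proposition}

\begin{proof}
As in Pogorelov's estimate, we add an auxiliary function to $\log\Phi_{ee}$ and maximize over the unit vectors $e$. Since $(\partial_eg)e=\nabla\Phi_{ee}$, one has $A_{ee}\ge\Gamma(\Phi_{ee})/\Phi_{ee}$. Hence (\ref{second}) implies
\begin{equation}\label{logee}
L\log\Phi_{ee}\ge\frac{\langle D^2W(T)ge,ge\rangle-V_{ee}}{\Phi_{ee}}\ge-\cD\,\frac{1+\Lambda^2}{\Phi_{ee}} .
\end{equation}

{\bf Step 1}. Let $h=re$ with $0<r\le1$, and put $z=T(x+h)-T(x)$. By (\ref{first}),
$$
Lu_h=\Tr\bigl(g^{-1}(x)g(x+h)\bigr)-d-\langle\nabla W(T),z\rangle+\langle\nabla V,h\rangle .
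$$
The first two terms together are at least $\log\det g(x+h)-\log\det g(x)$. Therefore
\begin{align*}
Lu_h\ge{}&\bigl[W(T+z)-W(T)-\langle\nabla W(T),z\rangle\bigr]
\\&-\bigl[V(x+h)-V(x)-\langle\nabla V,h\rangle\bigr]\ \ge\ -C\cD .
\end{align*}
We used $|z|\le K$ and the convexity of $W-w_1$. Here and in Step 2 the constants $c,C$ depend only on $B$. Further, $\nabla u_h=z-gh$ and $\langle z,h\rangle=u_h(x)+u_{-h}(x+h)\le2Kr^{1+\alpha}$. So
$$
\Gamma(u_h)\ge r^2\Phi_{ee}-4Kr^{1+\alpha}.
$$
The function $\psi_e=\bigl(u_{re}/(Kr^{1+\alpha})\bigr)^2$ takes values in $[0,1]$. By the last two estimates,
\begin{equation}\label{psi}
L\psi_e\ge c\,r^{-2\alpha}\Phi_{ee}-Cr^{-2}\cD .
\end{equation}

{\bf Step 2}. Fix a level $s\ge1$, take $r=s^{-1/2}$, and set
$$
G_e=\log\Phi_{ee}+\psi_e,\qquad G=\max_{|e|=1}G_e .
$$
Then $\log\Lambda\le G\le\log\Lambda+1$, and $\Phi_{ee}\ge\Lambda/3$ for every maximizing $e$. At a point where $\Lambda>s$, inequalities (\ref{logee}) and (\ref{psi}) give for such $e$
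$$
LG_e\ge(cs^\alpha-C\cD)\Lambda .
$$
The function $G$ is locally semiconvex. So the singular part of the measure $LG$ is non-negative, and almost everywhere its absolutely continuous part is at least $LG_e$ for a maximizing $e$.

Let $\chi$ be a non-decreasing Lipschitz function, equal to $0$ below $\log s+1$ and to $1$ above $\log s+2$. Then $\chi(G)$ vanishes on $\{\Lambda\le s\}$ and equals $1$ on $\{\Lambda>9s\}$. Integration by parts gives
\begin{equation}\label{level}
\int(cs^\alpha-C\cD)\Lambda\,\chi(G)\,d\mu\le-\int\chi'(G)\Gamma(G)\,d\mu\le0 .
\end{equation}
For regular data $\cD$ is bounded, so (\ref{level}) with large $s$ shows that $\Lambda$ is bounded. It also gives
$$
s^\alpha\int_{\Lambda>9s}\Lambda\,d\mu\le C\int_{\Lambda>s}\cD\Lambda\,d\mu,\qquad s\ge1 .
$$
Let $p\ge3$. Multiplying by $s^{p-2-\alpha}$ and integrating in $s$, we get
$$
\int\Lambda^p\,d\mu\le C_p+C_p\int\cD\Lambda^{p-\alpha}\,d\mu .
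$$
By Young's inequality $\int\Lambda^p\,d\mu\le C_p\int\cD^{p/\alpha}\,d\mu$.

{\bf Step 3}. Applying this to the reversed pair, we see that $\Lambda'$ is always bounded, and that it is controlled in case (I). In case (II) the target of the reversed pair is $\gamma$, and the required estimate is that of \cite{Kol13}. Namely, the first inequality in (\ref{logee}) gives $L\log\Lambda'\ge\Lambda'-\cD/\Lambda'$ in the sense of measures. Testing with $(\Lambda')^{p-1}$ we obtain $\int(\Lambda')^p\,d\mu\le\int\cD^{p/2}\,d\mu$.
\end{proof}

\section{$\Gamma_2$-operator and Hilbert--Schmidt norms}

In what follows $f$ is a tempered function with values in a Euclidean space of arbitrary dimension. We write inequalities with the sign $\lesssim$ and the norms $\|\cdot\|_*$ in the following sense. For every $p<\infty$ there exist $q<\infty$ and a controlled constant, both independent of $f$ and of the dimensions, such that the inequality holds with $\|\cdot\|_p$ on the left and $\|\cdot\|_q$ on the right. For example, $\|\cP f\|_*\lesssim\|f\|_*$.

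Multiplying $Nf$ by $|f|^{p-2}f$ and integrating, we find that $\|f\|_p\le\|Nf\|_p$ for $p\ge2$. Hence $\|Lf\|_p\le2\|Nf\|_p$.

\begin{lemma}\label{interp}
For $p\ge7$ one has, with a controlled constant $C$,
\begin{equation}\label{GN}
\|\Gamma(f)^{1/2}\|_p^2\le C\|f\|_{2p}\bigl(\|Lf\|_{2p/3}+\|f\|_{2p}\bigr).
\end{equation}
In particular,
\begin{equation}\label{GN1}
\|Df\|_*^2\lesssim\|f\|_*\|Nf\|_* .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{BE}) and Proposition \ref{opnorm}, ${\rm R}_{\infty,\mu}\ge-\cP g$. Put $b=\Gamma(f)$. The Bochner formula, summed over the components of $f$, gives
$$
\tfrac12Lb\ge\Gamma(f,Lf)-\cP b .
$$
Write $p=2m+1$. Multiply by $b^{m-1}$ and integrate by parts:
\begin{multline*}
\frac{m-1}2\int b^{m-2}\Gamma(b)\,d\mu
\\ \le\int\Bigl(b^{m-1}|Lf|^2+(m-1)b^{m-3/2}|Lf|\,\Gamma(b)^{1/2}+\cP b^m\Bigr)d\mu .
\end{multline*}
By the Cauchy inequality,
$$
\int b^{m-2}\Gamma(b)\,d\mu\le C_mE,\qquad E=\int\bigl(b^{m-1}|Lf|^2+\cP b^m\bigr)d\mu .
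$$
Another integration by parts yields
\begin{align*}
\int b^{m-1/2}\,\Gamma(f)\,d\mu&\le\int|f|\bigl(b^{m-1/2}|Lf|+mb^{m-1}\Gamma(b)^{1/2}\bigr)d\mu
\\&\le C_mE^{1/2}\Bigl(\int b^m|f|^2\,d\mu\Bigr)^{1/2}.
\end{align*}
The left-hand side is $Y^p$, where $Y=\|b^{1/2}\|_p$. By H\"older's inequality,
$$
E\le Y^{p-3}\|Lf\|_{2p/3}^2+Y^{p-1}\|\cP\|_p,\qquad \int b^m|f|^2\,d\mu\le Y^{p-1}\|f\|_{2p}^2 .
$$
Thus $Y^2\le C\|f\|_{2p}(\|Lf\|_{2p/3}+Y)$, which implies (\ref{GN}). Since $|Df|^2\le\Lambda\Gamma(f)$, we get (\ref{GN1}).
\end{proof}

\begin{corollary}\label{HS}
The functions $|\nabla\varphi|$ and $|D^2\varphi|=|g-I|$ are controlled.
\end{corollary}

\begin{proof}
Since $\nabla\varphi=T-x$, formula (\ref{first}) gives $N\nabla\varphi=\nabla v-\nabla w(T)$. Hence $\|\nabla\varphi\|_p\le\|N\nabla\varphi\|_p\le\|\cD\|_p$. It remains to apply (\ref{GN1}) to $f=\nabla\varphi$.
\end{proof}

\section{An integral Calabi-type estimate}

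In the classical argument one uses the term $S^2/d$, which we have discarded in (\ref{calabi}) and which disappears as $d\to\infty$. Instead, as in Yau's third order estimate \cite{Yau}, we combine Calabi's inequality with the equation for a trace of $g$. The trace which survives in infinite dimensions is
$$
\tau=\Tr(g+g^{-1}-2I).
$$

\begin{proposition}\label{third}
The functions $|D^3\varphi|$ and $|Lg|$ are controlled.
\end{proposition}

\begin{proof}
Put $b=1+S$. By Proposition \ref{opnorm} and Corollary \ref{HS}, the norms $|g^{2}-I|$ and $|g^{-2}-I|$ are controlled. Also $|A|\le\Tr A\le\Lambda S$. The quadratic parts of $V$ and $W$ contribute exactly $g^2-I$ and $g^{-2}-I$ to the right-hand sides of (\ref{second}). Using also $\partial_i\tau=\Tr[(I-g^{-2})\partial_ig]$, we find
\begin{equation}\label{sizes}
|Lg|+|Lg^{-1}|+\Gamma(g)+\Gamma(g^{-1})+\Gamma(\tau)\le\cP b .
\end{equation}
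Taking traces in (\ref{second}) we obtain
\begin{multline*}
L\tau=|g-g^{-1}|^2+\Tr\bigl[D^2w(T)(g^2-I)\bigr]
\\+\Tr\bigl[D^2v\,(g^{-2}-I)\bigr]+\Tr\bigl[(I+g^{-2})A\bigr].
\end{multline*}
Since $I+g^{-2}\ge2g^{-1}$, this gives
\begin{equation}\label{tau}
L\tau\ge2b-\cP .
\end{equation}

Let $m\ge1$. Multiply (\ref{calabi}) by $b^m$ and integrate:
$$
m\int b^{m-1}\Gamma(b)\,d\mu\le\int\cP b^{m+1}d\mu-2\int b^m\bigl[\Gamma(D^2v,g^{-1})+\Gamma(D^2w(T),g)\bigr]d\mu .
$$
In the last integral we move the derivative off $D^2v$ and $D^2w(T)$. By (\ref{sizes}) its absolute value is at most
$$
\int\cP\bigl(b^{m+1}+mb^{m-1/2}\Gamma(b)^{1/2}\bigr)d\mu .
$$
Therefore
\begin{equation}\label{cacc}
\int b^{m-1}\Gamma(b)\,d\mu\le C_m\int\cP b^{m+1}d\mu .
\end{equation}
Now multiply (\ref{tau}) by $b^{m+1/2}$. By (\ref{sizes}), the Cauchy inequality and (\ref{cacc}),
$$
2\int b^{m+3/2}d\mu\le\int\cP\bigl(b^{m+1/2}+(m+1)b^m\Gamma(b)^{1/2}\bigr)d\mu\le C_m\int\cP b^{m+1}d\mu .
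$$
The power of $b$ on the right is smaller than on the left, so $b$ is controlled by H\"older's inequality. It remains to use $|D^3\varphi|^2\le\Lambda^3S$ and (\ref{sizes}).
\end{proof}

\section{Meyer-type inequality and derivatives of higher order}

\subsection{Second derivatives of solutions of the linearized equation}

\begin{theorem}\label{meyer}
For tempered $f$ one has $\|D^2f\|_*\lesssim\|Nf\|_*$.
\end{theorem}

We follow the semigroup approach to Riesz transforms of Meyer \cite{Mey} and Bakry \cite{Bak}, in the bilinear form of \cite{CD}. The new point is that the coefficients and the curvature are controlled only in $L^p$. We therefore treat the commutators as errors of lower order and allow a loss of integrability.

Since $g^{-1}$ is bounded and $\langle x,T(x)\rangle\ge c|x|^2-C$ by (\ref{growth}), the function $L(1+|x|^2)^m$ is bounded from above for every $m$. Hence the diffusion generated by $L$ does not explode, and the symmetric Markov semigroup $e^{sL}$ preserves polynomial growth, with bounds linear in $s$. For tempered $f$ one has $L^je^{sL}f=e^{sL}L^jf$. By interior elliptic estimates $e^{sL}f$ is tempered too, again with bounds linear in $s$. So all the operators and integrals below make sense in the class of tempered functions.

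By Stein's theorem \cite{St}, for $1<p<\infty$,
\begin{equation}\label{stein}
\|N^je^{-sN}f\|_p\le C(p,j)\,s^{-j}e^{-s/2}\|f\|_p .
\end{equation}
This holds for vector-valued $f$ too, because an operator on $L^p$ extends to Hilbert-valued functions with the same norm. The Poisson semigroup is
$$
Q_t=e^{-tN^{1/2}}=\int_0^\infty\kappa_t(s)e^{-sN}ds,\qquad \kappa_t(s)=\frac{t\,e^{-t^2/(4s)}}{2\sqrt\pi\,s^{3/2}} .
$$
By scaling,
\begin{equation}\label{kappa}
\int_0^\infty|\partial_t\kappa_t(s)|\,ds=\frac Ct,\qquad \int_0^\infty|\partial_t\kappa_t(s)|\,dt=\frac{C'}s .
\end{equation}

The following inequality needs no assumption on the curvature. We include the standard martingale proof, which goes back to \cite{GV}.

\begin{lemma}\label{bilinear}
For tempered $u,\zeta$ and $1<p<\infty$, $p'=p/(p-1)$,
$$
\int_0^\infty\int\Gamma(Q_tu)^{1/2}\,|\partial_tQ_t\zeta|\,d\mu\ t\,dt\le C(p)\|u\|_p\|\zeta\|_{p'} .
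$$
\end{lemma}

\begin{proof}
The functions $e^{i\theta}Q_tu(x)$ and $e^{i\theta}Q_t\zeta(x)$ are harmonic for $L+\partial_t^2+\partial_\theta^2$. Start the corresponding diffusion from $\mu\otimes\delta_a\otimes\delta_0$ and stop it when $t$ reaches $0$. The two functions give vector-valued martingales. They are bounded in $L^p$ by $\|u\|_p$ and in $L^{p'}$ by $\|\zeta\|_{p'}$, because the $x$-component is stationary and independent of the others. Their quadratic variations grow at rates at least $2\Gamma(Q_tu)$ and $2|\partial_tQ_t\zeta|^2$.

The expected occupation measure of $(x,t)$ is $\mu\otimes\min(t,a)\,dt$. Apply the Cauchy inequality in time, then H\"older's inequality, and then Burkholder's square function inequality for Hilbert-valued martingales \cite{Bur}. This proves the claim with $\min(t,a)$ in place of $t$. Let $a\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meyer}]
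{\bf Step 1}. Differentiating the definition of $L$, we get
$$
\partial_iLf-L\partial_if=\Tr\bigl(\partial_i(g^{-1})D^2f\bigr)-\langle D^2W(T)ge_i,\nabla f\rangle .
$$
By Proposition \ref{third},
\begin{equation}\label{commD}
|[D,L]f|\le\cP\,(|D^2f|+|Df|).
\end{equation}
It is convenient to use the normalized gradient $Zf=JDf$, where $J=g^{-1/2}$, so that $|Zf|^2=\Gamma(f)$. One has $J=\frac1\pi\int_0^\infty R_\lambda\lambda^{-1/2}d\lambda$ with $R_\lambda=(\lambda+g)^{-1}$, and
\begin{gather*}
\partial_iR_\lambda=-R_\lambda(\partial_ig)R_\lambda,\\
LR_\lambda=-R_\lambda(Lg)R_\lambda+2\sum_{i,j}(g^{-1})_{ij}R_\lambda(\partial_ig)R_\lambda(\partial_jg)R_\lambda .
\end{gather*}
So $|DJ|$ and $\|LJ\|$ are controlled. By (\ref{commD}) and the Leibniz rule,
\begin{equation}\label{commZ}
|[Z,L]f|\le\cP\,(|D^2f|+|Df|),\qquad |D^2f|\le\cP\,(|Z^2f|+|Zf|).
\end{equation}

{\bf Step 2}. Apply (\ref{GN}) to $Df$ and put $Y=\|\Gamma(Df)^{1/2}\|_p$. By (\ref{commD}) and H\"older's inequality,
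$$
\|LDf\|_{2p/3}\le\|DLf\|_{2p/3}+C\,(Y+\|Df\|_p)
$$
with controlled $C$. The term containing $Y$ can be absorbed, and we obtain
$$
\|D^2f\|_*^2\lesssim\|Df\|_*\bigl(\|DNf\|_*+\|Df\|_*\bigr).
$$
Write $f_s=e^{-sN}f$. This inequality, (\ref{GN1}) and (\ref{stein}) give, uniformly in $s>0$,
$$
\|Df_s\|_*+\|D^2f_s\|_*\lesssim s^{-1}e^{-s/3}\|f\|_* .
$$
Let $\theta=1/2$ or $\theta=3/4$. Since $f_s=c_\theta\int_0^\infty\sigma^{\theta-1}(N^\theta f)_{s+\sigma}\,d\sigma$, it follows that
$$
\|Df_s\|_*+\|D^2f_s\|_*\lesssim s^{\theta-1}e^{-s/3}\|N^\theta f\|_* .
$$
By Duhamel's formula $[Z,e^{-sN}]f=\int_0^se^{-(s-\sigma)N}[Z,L]f_\sigma\,d\sigma$. Thus (\ref{commZ}) implies
\begin{equation}\label{commS}
\|[Z,e^{-sN}]f\|_*\lesssim s^\theta e^{-s/3}\|N^\theta f\|_* .
\end{equation}
Take $\theta=1/2$ and use the second identity in (\ref{kappa}). We get
\begin{equation}\label{commQ}
\int_0^\infty\|[Z,\partial_tQ_t]f\|_*\,dt\lesssim\|N^{1/2}f\|_* .
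\end{equation}
Next take $\theta=3/4$ and use $N^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-sN})s^{-3/2}ds$. Since $N^{-1/4}$ is a contraction in every $L^q$, we get
\begin{equation}\label{commN}
\|[Z,N^{1/2}]f\|_*\lesssim\|Nf\|_* .
\end{equation}

{\bf Step 3}. By the spectral theorem, for every tempered $\zeta$,
$$
\int\langle Zf,\zeta\rangle\,d\mu=4\int_0^\infty\int\langle\partial_tQ_tZf,\partial_tQ_t\zeta\rangle\,d\mu\ t\,dt .
$$
Substitute here
$$
\partial_tQ_tZf=-ZQ_tN^{1/2}f-[Z,\partial_tQ_t]f .
$$
The first term is estimated by Lemma \ref{bilinear} with $u=N^{1/2}f$. For the second one we use (\ref{commQ}) and the bound $t\|\partial_tQ_t\zeta\|_{p'}\le C\|\zeta\|_{p'}$, which follows from (\ref{kappa}). Taking the supremum over $\|\zeta\|_{p'}\le1$ we obtain
$$
\|Zf\|_*\lesssim\|N^{1/2}f\|_* .
$$
Apply this inequality first to $Zf$ and then to $N^{1/2}f$. With (\ref{commN}) this gives
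$$
\|Z^2f\|_*\lesssim\|N^{1/2}Zf\|_*\lesssim\|ZN^{1/2}f\|_*+\|Nf\|_*\lesssim\|Nf\|_* .
$$
The theorem follows from the second inequality in (\ref{commZ}).
\end{proof}

\subsection{Induction}

\begin{proposition}\label{higher}
The functions $|D^j\varphi|$, $1\le j\le k+2$, are controlled.
\end{proposition}

\begin{proof}
We know this for $j\le3$. Let $2\le m\le k$ and assume it for $j\le m+1$. By Theorem \ref{meyer} it suffices to show that $|LD^m\varphi|$ is controlled. For $m=2$ this is Proposition \ref{third}.

Let $m\ge3$ and differentiate (\ref{ma}) $m$ times. The terms in which all the derivatives fall on a single copy of $g$ or $T$ form $LD^m\varphi$. One more term is $D^mv$. The others are indexed by the partitions of the $m$ indices into blocks $I_1,\dots,I_l$ with $l\ge2$. Up to sign and the order of the blocks, they are
$$
\Tr\bigl(g^{-1}\partial_{I_1}g\cdots g^{-1}\partial_{I_l}g\bigr),\qquad
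D^lW(T)\bigl[\partial_{I_1}T,\dots,\partial_{I_l}T\bigr].
$$

The trace of a product of at least two matrices is bounded by the product of their Hilbert--Schmidt norms. So the first tensor has norm at most $(\Lambda')^l\prod_i|D^{|I_i|+2}\varphi|$, and here $|I_i|+2\le m+1$.

For the second tensor we regard $D^nT$ as a linear map $(\R^d)^{\otimes n}\to\R^d$. Its operator norm is $\Lambda$ for $n=1$, and its Hilbert--Schmidt norm is $|D^{n+1}\varphi|$ for $n\ge2$. The contribution of $w$ is at most $|D^lw(T)|\prod_i\|D^{|I_i|}T\|$. The quadratic part of $W$ contributes only for $l=2$. Then one of the blocks, say $I_1$, has at least two elements, and the contribution is at most $|D^{|I_1|}T|\,\|D^{|I_2|}T\|$. All these quantities are controlled.
\end{proof}

\section{Passage to the Wiener space}

\begin{proof}[Proof of Theorem \ref{main}]
We write the proof for $X=\R^\infty$. For $X=\R^d$ one simply omits the conditional expectations.

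{\bf Step 1}. Let $E_n$ be the conditional expectation given the first $n$ coordinates, and put $U_n=e^{\mathcal L/n}$. In case (I) set $v_n=U_n^2E_nv$ and $w_n=U_n^2E_nw$. By Mehler's formula these are regular data on $\R^n$ satisfying (I) with the same $B$.

In case (II) we treat $w_1$ in the same way. We replace the convex function $U_nE_nw_0$ by its largest $R_n$-Lipschitz minorant, which is convex, and then apply $U_n$ once more. The minorants converge in all $L^p(\gamma)$ as the Lipschitz constant grows, and $U_n$ maps $L^p(\gamma)$ continuously to $W^{k,p}(\gamma)$ for $1<p<\infty$. So, if $R_n$ grows fast enough, in both cases
$$
v_n\to v,\quad w_n\to w\quad\mbox{in every }W^{k,p}(\gamma).
$$

The functions $e^{\pm v_n}$ and $e^{-w_n}$ are bounded in every $L^p(\gamma)$. Indeed, a function $f$ with increments as in (I) differs by at most $B$ from the $B$-Lipschitz function $\inf_h(f(x+h)+B|h|)$, so the Gaussian concentration applies. For the convex part we use the inequality
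$$
\log\int e^{-f}d\gamma\le-\int f\,d\gamma+\frac12\int|\nabla f|^2d\gamma .
$$
It holds for every convex $f$ by Talagrand's transportation inequality and the variational formula for the entropy.

Hence $e^{-v_n}\to e^{-v}$ and $e^{-w_n}\to e^{-w}$ in every $L^p(\gamma)$. After adding constants which tend to zero, $\mu_n=e^{-v_n}\gamma$ and $\nu_n=e^{-w_n}\gamma$ are probability measures. By concentration, $\int e^{v_n}d\gamma$ is then bounded in terms of $B$ only. So the norm of $L^p(\gamma)$ is dominated by that of $L^{2p}(\mu_n)$.

Let $T_n=I+\nabla\varphi_n$ be the optimal mapping of $\mu_n$ onto $\nu_n$, with $\int\varphi_n\,d\gamma=0$. Propositions \ref{opnorm} and \ref{higher} and the Gaussian Poincar\'e inequality in $L^p$ give (\ref{main-est}) for $\varphi_n,v_n,w_n$. The right-hand sides converge to that for $v,w$. A subsequence of $\varphi_n$ therefore converges weakly in every $W^{k+2,p}(\gamma)$ to some $\varphi\in\DD^{k+2}$, whose norms satisfy the required bound.

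{\bf Step 2}. We identify $\varphi$. The couplings $\pi_n=(I,T_n)_\#\mu_n$ are tight. Along a subsequence they converge weakly to a coupling $\pi_\infty$ of $\mu$ and $\nu$. By lower semicontinuity its cost is at most $\liminf\int|\nabla\varphi_n|^2d\mu_n<\infty$. So the unique optimal coupling $\pi=(I,T)_\#\mu$ of \cite{FU04} exists.

Let $\psi_n$ be the dual potential. Thus $\varphi_n(x)+\psi_n(y)\ge-\frac12|x-y|_H^2$, with equality for $y=T_n(x)$. In particular, the norms $\|\varphi_n\|_{L^2(\mu_n)}$ and $\|\psi_n\|_{L^2(\nu_n)}$ are bounded. The measure
$$
\pi_n'=\min\bigl(1,e^{v(x)-v_n(x)},e^{w(y)-w_n(y)}\bigr)\cdot\pi
$$
has mass $1-o(1)$, and its marginals are dominated by $\mu_n$ and $\nu_n$. By the Cauchy inequality,
\begin{align*}
\frac12W_2^2(\mu,\nu)&\ge-\int\bigl(\varphi_n(x)+\psi_n(y)\bigr)d\pi_n'
\\&=-\int\varphi_n\,d\mu_n-\int\psi_n\,d\nu_n+o(1)=\frac12\int|\nabla\varphi_n|^2d\mu_n+o(1).
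\end{align*}
Consequently $\pi_\infty=\pi$ and $\int|\nabla\varphi_n|^2d\mu_n\to W_2^2(\mu,\nu)$. For bounded continuous $F$ we may pass to the limit in
$$
\int F(x)(y_i-x_i)\,d\pi_n=\int F\,\partial_i\varphi_n\,d\mu_n,
$$
because $y_i-x_i$ is bounded in $L^2(\pi_n)$. This gives $T=I+\nabla\varphi$.

{\bf Step 3}. Weak convergence and convergence of the norms imply $\nabla\varphi_n\to\nabla\varphi$ in $L^2(\mu)$. Hence this convergence holds in measure and in $L^2(\gamma)$. Since $\varphi_n$ is bounded in $W^{4,2}(\gamma)$, the chaos expansion shows that $D^2\varphi_n\to D^2\varphi$ and $\mathcal L\varphi_n\to\mathcal L\varphi$ in $L^2(\gamma)$.

Also $w_n(T_n)\to w(T)$ in measure. Indeed, $w_m(T_n)\to w_m(T)$ for fixed $m$, while $\int|w_n-w_m|\,d\nu_n$ and $\int|w-w_m|\,d\nu$ are small for large $m,n$. Pass to a subsequence converging almost everywhere. Since $\det_2$ is continuous in the Hilbert--Schmidt norm, the equation (\ref{MA}) for $\varphi_n$ turns into (\ref{MA}) for $\varphi$. Fatou's lemma gives the invertibility of $I+D^2\varphi$ and the rest of (\ref{main-est}).
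\end{proof}

\begin{remark}\label{sharp}
Let $d=1$ and $v=0$. Equation (\ref{ma}) expresses $w(T)$ through $\varphi'$ and $\varphi''$. So $\varphi$ cannot have $k+3$ Sobolev derivatives unless $w$ locally has $k+1$.

Now let $w(y)=y^4\sin^2y+c$. Then $w\in\DD^\infty$ and $e^{-w}$ is bounded. Let $\rho$ be the Gaussian density. For large $y$ one has $\rho(T^{-1}(y))\ge\nu([y,\infty))\ge e^{-Cy^2}$, and therefore
$$
\int(\Phi'')^2\,d\gamma=\int\frac{\rho(T^{-1}(y))^2}{\rho(y)}\,e^{w(y)}\,dy=\infty .
$$
Thus smoothness of the data alone does not even give $\varphi\in W^{2,2}(\gamma)$.
\end{remark}

\section{A remark on geodesic convexity}

The volume comparison and the diameter bound in \cite[Section 9]{Kol14} are proved under the assumption that any two points of $M$ are joined by a shortest geodesic. It is asked there whether this assumption can be removed. The term $\frac14A$ in (\ref{BE}) shows that it can. We drop the assumptions of the previous sections.

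\begin{proposition}
Let $\mu=e^{-V}dx$, where $V$ is smooth and convex on $\R^d$, and let $\nu$ be the uniform measure on a bounded open convex set $\Omega$. Then $M=(\R^d,D^2\Phi,\mu)$ is geodesically convex.
\end{proposition}

\begin{proof}
Approximate $\Omega$ by smooth uniformly convex domains $\Omega_n=\{h_n<0\}$, where $D^2h_n>0$. Let $\nabla\Phi_n$ transport the normalized restriction of $\mu$ to the ball $B_n$ of radius $n$ onto the uniform measure on $\Omega_n$. Then $\Phi_n\in C^\infty(\overline{B}_n)$ by \cite{Caf96}, \cite{Urb}. The limit $\Phi$ is strictly convex \cite{CEF}, so the interior estimates give $\Phi_n\to\Phi$ smoothly on compact sets.

The boundary of $B_n$ is strictly convex in the metric $g=D^2\Phi_n$. Indeed, it has two defining functions, $f_1=|x|^2-n^2$ and $f_2=h_n(\nabla\Phi_n)$. At a boundary point $\nabla f_2=\lambda\nabla f_1$ with $\lambda>0$. The Christoffel symbols are $\frac12g^{kl}\partial_lg_{ij}$, so the third derivatives cancel in
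$$
\lambda D^2_Mf_1+D^2_Mf_2=2\lambda I+g\,D^2h_n\,g>0 .
$$
Hence two given points are joined, for large $n$, by a shortest unit speed geodesic $c_n$ lying inside $B_n$. Its length is bounded in $n$. For some $\delta>0$ its first and last pieces of length $\delta$ stay in a fixed compact set.

Along $c_n$ put $a^2=A(\dot c_n,\dot c_n)=\Tr[(g^{-1}\dot g)^2]$. Since the target density is constant, the source measure is $e^{-P}{\rm vol}_g$ with $\dot P=-\frac12\Tr(g^{-1}\dot g)$. So $|\dot P|\le\frac12\sqrt d\,a$. By (\ref{BE}), ${\rm Ric}(\dot c_n,\dot c_n)+\ddot P\ge a^2/4$. For every $\eta$ vanishing at the endpoints the second variation formula gives
$$
\frac14\int\eta^2a^2\le(d-1)\int\dot\eta^2+\sqrt d\int|\eta\dot\eta|\,a .
$$
Take $\eta$ linear on the two end pieces and equal to $1$ between them. We see that $\int a^2$ is bounded in $n$.

For each fixed vector $e$, the derivative of $\log\langle ge,e\rangle$ along $c_n$ is at most $a$ in absolute value. So $g\ge cI$ on $c_n$, and the Euclidean lengths of $c_n$ are bounded. Thus all $c_n$ lie in one compact set, and a subsequence converges to a shortest geodesic of $M$.
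\end{proof}

\end{document}
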